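\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\Real}{\mathop{\rm Re}}
\newcommand{\Image}{\mathop{\rm Im}}

\begin{document}

\begin{center}
{\bf\large On the critical line zeros of functions of degree two\\ in the Selberg class}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf \S 1. Introduction. Statement of the main result}\end{center}

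By a theorem of A.~Selberg \cite{S42}, the critical line contains a positive proportion of the zeros of the Riemann zeta-function. The proportion is now known to exceed two thirds \cite{AF,Lam}. Selberg later described by axioms a class $\mathcal S$ of Dirichlet series for which he expected the Riemann hypothesis to hold \cite{S92}, and one may ask whether his theorem follows from these axioms. In degree less than two it does, because the only non-constant members of $\mathcal S$ there are $\zeta(s)$ and shifted Dirichlet $L$-functions \cite{KP1,KP7}.

In degree two the theorem was proved by J.\,L.~Hafner \cite{H1,H2} for cusp forms of level one, and by I.\,S.~Rezvyakova \cite{Rez} for holomorphic cusp forms of any level, weight and character. For numerical bounds see \cite{AT}. These proofs need a power saving in a shifted convolution sum, and they obtain it from modularity. For a function given only by the axioms no such estimate is available; in \cite{MSR} infinitely many critical zeros are found under additional assumptions. It is conjectured that an Euler product and one functional equation imply modularity. This has been established for various small conductors \cite{CF,KP22,Zh}; see also \cite{B+,BLZ}. In the present paper we prove Selberg's theorem in degree two without assuming that the function comes from a modular form, and without any assumption on its twists.

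Recall that $L(s)=\sum_{n\ge1}\lambda(n)n^{-s}$ belongs to $\mathcal S$ if the following conditions hold.
\begin{itemize}
\item $\lambda(n)\ll_\varepsilon n^\varepsilon$, and $(s-1)^mL(s)$ is entire of finite order for some $m\ge0$.
\item $\ln L(s)=\sum b(n)n^{-s}$, where $b$ is supported on prime powers and $b(n)\ll n^{\theta}$ for some $\theta<1/2$. In particular $\lambda$ is multiplicative.
\item A function $\Lambda(s)=Q^s\prod_j\Gamma(l_js+\mu_j)L(s)$ with $Q>0$, $l_j>0$, $\Real\mu_j\ge0$ satisfies $\Lambda(s)=\epsilon\,\overline{\Lambda(1-\bar s)}$ with $|\epsilon|=1$.
\end{itemize}
The degree of $L$ is $2\sum l_j$. In degree two the conductor is $D=4\pi^2Q^2\prod l_j^{2l_j}$. We take the Ramanujan hypothesis in the form
\begin{equation}\label{div}
|\lambda(n)|\le\tau(n)^A\quad\text{for some }A\ge1,
\end{equation}
where $\tau$ is the divisor function. Every polynomial Euler product $\prod_p\prod_{j\le d}(1-\alpha_j(p)p^{-s})^{-1}$ with $|\alpha_j(p)|\le1$ satisfies \eqref{div}.

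\begin{theorem}\label{main}
Let $L\in\mathcal S$ have degree two and rational conductor, and let \eqref{div} hold. Let $N_0(T)$ be the number of distinct zeros $\frac12+it$ of $L$ with $0<t\le T$. Then there is $c=c(L)>0$ such that $N_0(T)\ge cT\ln T$ for all large $T$.
\end{theorem}

The number of non-trivial zeros with $0<\Image s\le T$ is asymptotic to $\pi^{-1}T\ln T$. Hence we obtain

\begin{corollary}
For every such $L$, the zeros on the critical line have positive lower density among all non-trivial zeros.
\end{corollary}

The gamma factors in Theorem~\ref{main} are arbitrary. We assume no lower bound for the $\lambda(p)$, no Rankin--Selberg asymptotics, and none of Selberg's orthonormality conjectures. The two restrictions we do impose, \eqref{div} and $D\in\Q$, hold for all known functions of degree two in $\mathcal S$. We have not been able to remove them.

\begin{center}{\bf \S 2. Main and auxiliary statements}\end{center}

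From now on $L\in\mathcal S$ has degree two and satisfies \eqref{div}. Implied constants may depend on $L$. We write $e(x)=e^{2\pi ix}$, $\overline L(s)=\overline{L(\bar s)}$, and
$$
E(x)=\exp\sum_{p\le x}\frac{|\lambda(p)|^2}{p},\qquad \fm(x)=\frac{E(x)}{\ln x}.
$$
We call $L$ \emph{sparse} if $E(x)/E(y)\ll(\ln x/\ln y)^{1/10}$ for all $2\le y\le x$.

\begin{theorem}\label{abc}
a) If $L$ is not sparse and $D\in\Q$, then either $L(s)=L(s,\pi)$ for a unitary cuspidal automorphic representation $\pi$ of $\GL_2$ over $\Q$, or $L(s)=L(s+it_1,\chi_1)L(s+it_2,\chi_2)$ with primitive characters $\chi_j$ and real $t_j$.

b) If $L$ is sparse, then $N_0(T)\gg T\ln T$.

c) If $L(s)=L(s,\pi)$ with $\pi$ as in a), then $N_0(T)\gg T\ln T$.
\end{theorem}

A Dirichlet $L$-function has $\gg T\ln T$ distinct critical zeros up to height $T$ (see \cite{Bau}), so Theorem~\ref{main} follows. Statement c) is contained in \cite{Rez} for holomorphic forms; see \cite{AT} for forms with trivial character. We prove it along with b) in order to cover all $\pi$. Sparse functions presumably do not exist, but we do not prove this.

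A vertical shift of $L$ only moves its pole along the line $\Real s=1$, so we may assume that $\sum\Image\mu_j=0$. Then by Stirling's formula, in vertical strips and as $t=\Image s\to\pm\infty$,
\begin{equation}\label{stir}
L(s)=\epsilon_\pm\Big(\frac{Dt^2}{4\pi^2}\Big)^{1/2-s}e^{2it}\big(1+O(|t|^{-1})\big)\overline L(1-s),\qquad|\epsilon_\pm|=1 .
\end{equation}
Put $x(t)=\sqrt D\,t/2\pi$. The function $Z(t)=e^{i\vartheta(t)}L(\frac12+it)$ is real for a smooth phase with $\vartheta'(t)=\ln x(t)+O(1/t)$. Fix a smooth real $V$ with $V(u)=1$ for $u\le-1$ and $V(u)+V(-u)=1$. The usual contour argument \cite[\S5.2]{IK} gives, for $t\asymp T$ and $1\le\Delta\le\ln T$,
\begin{equation}\label{afe}
L(\tfrac12+it)=B(t)+e^{-2i\vartheta(t)}\overline{B(t)}+O(T^{-1/4}),\quad
B(t)=\sum_n\frac{\lambda(n)}{n^{1/2+it}}V\Big(\frac{\ln(n/x(t))}{\Delta}\Big).
\end{equation}

For multiplicative $\rho$ with $0\le\rho\le\tau^{O(1)}$ we have \cite[Theorem 01]{HT}
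\begin{equation}\label{ht}
\sum_{n\le x}\rho(n)\ll\frac{x}{\ln x}\exp\sum_{p\le x}\frac{\rho(p)}p .
\end{equation}
Put $w_j(u)=u^je^{-2\pi u}$ for $j\ge1$. It follows that for $X\ge3$ and $X'>0$, with $C=C(A)$,
\begin{equation}\label{mass}
\sum_n\frac{|\lambda(n)|^2}{n}\,w_j(n/X')^2\ll_j\fm(X)\big(2+|\ln(X'/X)|\big)^{C}.
\end{equation}
For statement a) we study the function
$$
F(x,y)=\sum_{n\ge1}F_n(y)e(nx),\qquad F_n(y)=\lambda(n)n^{-1/2}w_1(ny).
$$

\begin{lemma}\label{trans}
Let $c$ be a positive integer multiple of $D$, and let $x\ne0$, $cx+1>0$. Then
$$
F\Big(\frac{x}{cx+1},\frac{y}{(cx+1)^2}\Big)=F(x,y)+O(y^{1/3}),
$$
provided that $c$, $|x|^{\pm1}$ and $(cx+1)^{-1}$ are at most $\ln(1/y)$.
\end{lemma}

\begin{proof}
We suppress factors $y^{-\varepsilon}$. Let $z=x+iy$ and $g(z)=\sum\lambda(n)n^{1/2}e(nz)$, so that $F=yg$. Define $\tilde g,\tilde F$ in the same way from $\overline\lambda$. By Mellin inversion,
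$$
g(z)=\frac1{2\pi i}\int_{(3/5)}\Gamma(s+\tfrac12)L(s)(-2\pi iz)^{-s-1/2}ds+O(1).
$$
The half-line $xt>0$ contributes $O(1)$. On the other half-line the integrand is $\ll(1+|t|)^{3/5}|L(s)|e^{-|ty/2x|}$. There \eqref{stir} agrees with the functional equation of weight two and level $D$, up to a constant factor and a relative error $O(1/|t|)$. By \eqref{afe}, the mean value theorem and convexity, $\int_{-U}^U|L(\frac35+it)|^2dt\ll U^{1+\varepsilon}$. So the relative error contributes $O(y^{-3/5})$. Substituting $1-s$ for $s$ we find
$$g(z)=\eta\,(Dz^2)^{-1}\tilde g(-1/Dz)+O(y^{-3/5}),$$
where $|\eta|=1$ and $\eta$ depends only on the sign of $x$. Since $\tilde g\ll y^{-3/2}$ and $\tilde g'\ll y^{-5/2}$, this gives
$$
F(x,y)=\eta\,\tilde F\big(-1/(Dx),\,y/(Dx^2)\big)+O(y^{2/5}).
$$
The substitution in the lemma preserves $y/x^2$ and the sign of $x$, and it changes $1/(Dx)$ by an integer.
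\end{proof}

When $D\in\Q$ we fix a positive integer $N$ with $N/D\in\Z$. Let $G=\SL_2(\R)$ and
$$
\bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\ba(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad
\bn^-(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix}.
$$
If $\gamma\in G$ has bottom row $(c,d)$ and $cx+d>0$, then
\begin{equation}\label{coord}
\gamma\,\bn(x)\ba(y)=\bn(\gamma x)\,\ba\Big(\frac y{(cx+d)^2}\Big)\bn^-\Big(\frac{cy}{cx+d}\Big).
\end{equation}
We say that a function on $G$ has \emph{level} $M$ if it is left invariant under $\Gamma(M)$. It has \emph{height} at most $Y$ if it vanishes at $h$ whenever the lattice $\Z^2h$ has a non-zero vector shorter than $1/Y$. Means and norms $\|\cdot\|_1,\|\cdot\|_2$ refer to the invariant probability measure on $\Gamma(M)\backslash G$.

Let $\cH$ be the space of smooth functions of finite level, finite height and mean zero. Put
$$S(\psi)^2=\sum_\partial\|\partial\psi\|_2^2,$$
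where $\partial$ runs over the products of at most three right derivatives along $\ba$ and $\bn^-$. It is essential that no derivative along $\bn$ occurs. For $X\ge3$, $y=e^{-K}$ and a smooth compactly supported map $f:\R\times\R_+\to\cH$, define
$$
I(f)=\iint\overline{F(x,ty/X)}\;f(x,t)\big(\bn(x)\ba(ty)\big)\,dx\,\frac{dt}t .
$$

Statement a) rests on the next two lemmas, in which $D\in\Q$. The first says that the correlation of $F$ with a function on a congruence quotient cannot disappear as $y\to0$. The second provides such a correlation at one scale.

\begin{lemma}[main lemma]\label{lim}
For each $X\ge3$ there is a linear functional $\ell_X$ on $\cH$, invariant under left translation by $\bn(1)$ and $\bn^-(N)$, with the following property. Let $\alpha\in C_c^\infty(\R\times\R_+)$, and let $\psi\in\cH$ have level $M$ and height at most $Y$, where $N\mid M$ and $Y\ge2$. Then for $K\ge\max(K_0(\alpha,M),\ln^2Y)$,
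$$
I(\alpha\psi)=\ell_X(\psi)\iint\alpha\,dx\,\frac{dt}t+O_{\alpha,M}\big(K^{-1}\fm(X)^{1/2}S(\psi)\big),
$$
uniformly in $X$.
\end{lemma}

\begin{lemma}\label{approx}
Suppose that $L$ is not sparse. There are a multiple $M$ of $N$ and intervals $J_j$ with $\min J_j\to\infty$ such that
$$
\mathfrak M_j:=\int_{J_j}\int_0^1|F(x,1/X)|^2dx\,\frac{dX}X\asymp\int_{J_j}\fm(X)\frac{dX}X
$$
and the following holds. For every $\gamma\in\Gamma(M)$ with bottom row $(c,d)$, and every continuous $\alpha$ with compact support in $\{cx+d>0,\ y>0\}$,
$$
\frac1{\mathfrak M_j}\int_{J_j}\iint\alpha(x,y)\,F\Big(\gamma x,\frac{y}{X(cx+d)^2}\Big)\overline{F\Big(x,\frac yX\Big)}\,dx\,dy\,\frac{dX}X\longrightarrow\iint\alpha\,dx\,dy .
$$
\end{lemma}

For b) and c) we use Selberg's mollifier, built as a product in the manner of Radziwi\l\l{} and Soundararajan \cite{RS}. Let $\exp_k$ be the Taylor polynomial of degree $k$ of the exponential. Put
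$$
\delta_j=2^{-j},\quad z_j=T^{\delta_j^2},\quad Q_j=\frac{E(T)}{E(z_j)},\quad
\varphi_j(t)=\prod_{k\ge j}\exp_k\Big(-\frac12\sum_{z_{k+1}<p\le z_k}\frac{\lambda(p)}{p^{1/2+it}}\Big).
$$
Then $Q_j\ll\delta_j^{-O(1)}$, and for large $j$ the Dirichlet polynomial $\varphi_j$ has length at most $T^{\delta_j/100}$.

\begin{lemma}\label{sel}
Let $j$ be large, $\delta_j\ge(\ln T)^{-1/3}$ and $b\ge1$. Let $v$ be smooth and supported in a subinterval of $(-\infty,2\ln T]$ of length $b\delta_j\ln T$, with $v^{(k)}\ll_k(\delta_j\ln T)^{-k}$ for $k\ge0$. Let $\Omega$ be one of $\varphi_j^2$, $|\varphi_j|^2$, $\overline{\varphi_j}^{\,2}$, and write
$$\Omega(t)\sum_n\lambda(n)n^{-1/2-it}v(\ln n)=\sum_{r\in\Q_+}c(r)r^{-it}.$$
Then for every interval $\mathcal I\subset[\frac12\ln T,2\ln T]$ of length $|\mathcal I|\ge1$,
$$
\sum_r|c(r)|^2\ll b^2Q_j,\qquad
\sum_{\ln r\in\mathcal I}|c(r)|^2\ll b^2Q_j\Big(\frac{|\mathcal I|}{\ln T}+e^{-1/(2\delta_j^2)}\Big).
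$$
For $k\le j$, the sum of the squared moduli of the coefficients is $O(Q_j)$ for $(\varphi_k/\varphi_j)^2$ and $O(E(T))$ for $\varphi_k^2$.
\end{lemma}

\begin{center}{\bf \S 3. Proof of statement a) of Theorem~\ref{abc}}\end{center}

\emph{The functional is non-zero for some $X$.} Take $M$ from Lemma~\ref{approx}. The matrices $h=\bn(x)\ba(y)\bn^-(u)$ form an open subset of $G$, with coordinates $x(h),y(h),u(h)$. Fix a non-zero smooth $b\ge0$ with compact support in this set, and put
$$
\psi_X(h)=\sum_{\gamma\in\Gamma(M)}b(\gamma h)\Big(F\big(x(\gamma h),y(\gamma h)/X\big)-c_X\Big),\qquad
b^*(h)=\sum_{\gamma\in\Gamma(M)}b(\gamma h).
$$
The constant $c_X$ is chosen so that the mean is zero. Integrating the Fourier series of $F$ term by term gives $c_X\ll1/X$. The height of $\psi_X$ is bounded independently of $X$. The derivatives in $S$ do not involve $\partial/\partial x$, so $S(\psi_X)\ll\fm(X)^{1/2}$ by \eqref{mass}.

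Fix $\alpha\ge0$ with $\iint\alpha\,dx\,dt/t=1$. For fixed $K$, only finitely many $\gamma$ contribute to $I(\alpha\psi_X)$. By \eqref{coord} and Lemma~\ref{approx},
$$
\frac1{\mathfrak M_j}\int_{J_j}I(\alpha\psi_X)\frac{dX}X\longrightarrow\iint\alpha(x,t)\,b^*\big(\bn(x)\ba(te^{-K})\big)dx\,\frac{dt}t .
$$
As $K\to\infty$, the right side tends to the mean of $b^*$, by equidistribution of horocycles. So there is $c_1>0$ such that for each large $K$ some $X$ satisfies $|I(\alpha\psi_X)|\ge c_1\fm(X)$. The error term in Lemma~\ref{lim} is $O(\fm(X)/K)$. Taking $K$ large, we obtain $\ell_X(\psi_X)\ne0$. We fix this $X$ and write $\ell=\ell_X$.

\emph{Hecke operators.} By \eqref{mass} and inequality \eqref{trace} below, $I(\alpha\psi)\ll_X K^{C}S(\psi)$. Hence $\ell(\psi)\ll_X(\ln Y)^{2C}S(\psi)$ for $\psi$ of level $M$ and height at most $Y$. Thus for such $\psi$ we have $\ell(\psi)=\int\psi\overline\Phi$, where $\Phi$ is a non-constant distribution of moderate growth on $\Gamma(M)\backslash G$. Translation by $\bn(1)$ changes $\Phi$ by a constant and has finite order. So it fixes $\Phi$, and $\Phi$ is invariant under $\Gamma_1(M)$.

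Let $p\nmid M$. The matrices $\bn(M)$ and $\bn^-(M)$ preserve $\ell$, and they generate $\Gamma(M)/\Gamma(Mp^k)\cong\SL_2(\Z/p^k)$. Therefore $\ell(\psi)=\int\psi\overline\Phi$ also for $\psi\in\cH$ of level $Mp^k$.

For functions invariant under $\bn(M)$, let $\Pi^\flat$ be the projection which keeps the Fourier modes $e(mx)$ with $m$ a $p$-adic unit. If $p\nmid n$, then $F_{p^rn}(y)=\lambda(p^r)p^{-r/2}F_n(p^ry)$. Insert this into $I$, with a weight $\alpha$ whose periodization modulo $M$ does not depend on $x$, and let $K\to\infty$. For all $\bn(M)$-invariant $\psi$ of level $Mp^k$ we obtain
$$
\ell\big((\Pi^\flat\psi)(\ba(p^r)\,\cdot\,)\big)=\overline{\lambda(p^r)}\,p^{-r/2}\,\ell(\Pi^\flat\psi).
$$
By duality, $\Pi^\flat U_{p^r}\Phi=\lambda(p^r)\Pi^\flat\Phi$, where
$$U_{p^r}\Phi(h)=p^{-r/2}\sum_{j\bmod p^r}\Phi(\ba(p^{-r})\bn(j)h).$$
The normalized Hecke operator $T_{p^r}$ differs from $U_{p^r}$ by terms whose frequencies are divisible by $p$. So $\Pi^\flat$ annihilates $(T_{p^r}-\lambda(p^r))\Phi$, and this distribution is invariant under both $\Gamma(M)$ and $\bn(1/p)$. These generate a dense subgroup of $G$: otherwise they would generate a lattice containing $\Gamma(M)$ with finite index, whereas $\bn(1/p)\bn^-(M)$ has non-integral trace. Hence $(T_{p^r}-\lambda(p^r))\Phi$ is constant.

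Convolve $\Phi$ on the right with a suitable test function of integral zero, and project onto a weight and a character modulo $M$. We get a smooth function $\Phi_1\ne0$ of uniform moderate growth with $T_{p^r}\Phi_1=\lambda(p^r)\Phi_1$ for all $p\nmid M$ and all $r$. We regard it as a function on the adelic group $\GL_2$.

If the constant term of $\Phi_1$ vanishes, then $\Phi_1$ decreases rapidly \cite[I.2]{MW}. It then has a non-zero projection to some cuspidal $\pi$, and we put $L_1(s)=L(s,\pi)$.

Otherwise, decompose the constant term under the finite group of diagonal matrices modulo $M$. This gives characters $\chi_1,\chi_2$ and a continuous function $u\neq0$ on $\R$ with
$$
\sum_{j+k=r}\chi_1(p)^j\chi_2(p)^k\,u\big(t+(j-k)\ln p\big)=\lambda(p^r)u(t)\qquad(p\nmid M,\ r\ge1).
$$
A non-zero closed translation invariant subspace of $C(\R)$ contains an exponential \cite{Sch}. So these equations have a solution $e^{\nu t}$. Since $\lambda(p)$ is bounded, $\nu$ is purely imaginary. We take the $\chi_j$ primitive and put $L_1(s)=L(s-\nu,\chi_1)L(s+\nu,\chi_2)$.

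\emph{The remaining factors.} In both cases $L$ and $L_1$ have the same Euler factors at $p\nmid M$. We finish as in \cite{MM}. The quotient of the completed functions is a finite product of local factors, holomorphic and non-zero for $\Real s\ge\frac12$. By the functional equations it is entire without zeros, and it has order at most one. Thus $L/L_1$ equals $e^{a_0+a_1s}$ times a quotient of two gamma factors of equal degree. By Stirling's formula, $L/L_1\sim a_2s^{a_3}e^{a_4s}$ as $|s|\to\infty$ in $\Real s\ge2$. Letting $s\to+\infty$ gives $a_2=1$ and $a_3=a_4=0$. Then the almost periodic function $(L/L_1)(2+it)$ tends to $1$, and so $L=L_1$. \hfill$\square$

\begin{center}{\bf \S 4. Proof of statements b) and c) of Theorem~\ref{abc}}\end{center}

Let $\Av$ denote the average over $t\in[T,2T]$ with a fixed smooth probability weight in $t/T$. We choose a large $j_0$, then a large $h$, and finally let $T\to\infty$. Put $\delta=\delta_{j_0}$ and $\varphi=\varphi_{j_0}$. We first split the sum \eqref{afe} as $B=B_0+B_1$ in such a way that
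\begin{equation}\label{edge}
\Av|B_1\varphi^2|\ll\delta^{3/10}+o(1).
\end{equation}

In case c) take $\Delta=\delta\ln T$ and $B_1=0$.

In case b) take $\Delta=1$. Use a smooth partition of unity in $\ln n/\ln T$ with the following pieces: the piece $B_0$ has $n\le T^{1-\delta}$; for $j\ge j_0$ with $\delta_j\ge(\ln T)^{-1/3}$, the piece $B^{(j)}$ has $T^{1-4\delta_j}\le n\le T^{1-\delta_j}$; the last piece $B^*$ has $\ln(T/n)\ll(\ln T)^{2/3}$. Since $L$ is sparse, $Q_j\ll\delta_j^{-1/5}$ and $E(T)\ll(\ln T)^{1/10}$. The polynomial $B^{(j)}\varphi_j^2$ has length below $T$. By the mean value theorem for Dirichlet polynomials and Lemma~\ref{sel},
$$
\Av|B^{(j)}\varphi^2|\le\big(\Av|B^{(j)}\varphi_j^2|^2\big)^{1/2}\big(\Av|\varphi/\varphi_j|^4\big)^{1/2}\ll\delta_j^{1/2}Q_j\ll\delta_j^{3/10}.
$$
In $B^*$ we have $n\ll T$, and we separate $n$ from $x(t)$ by Fourier inversion. Then \eqref{ht} gives $\Av|B^*\varphi^2|\ll(\ln T)^{-1/6}E(T)=o(1)$. Summing over $j$ proves \eqref{edge}.

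Fix a smooth even $\kappa_0\ge0$ with support in $[-1,1]$ and integral $1$. Let
$$\kappa(u)=\frac{\ln T}h\,\kappa_0\Big(\frac{u\ln T}h\Big),\qquad \hat\kappa(\xi)=\int\kappa(u)e^{i\xi u}du\ll\Big(1+\frac{h|\xi|}{\ln T}\Big)^{-1}.$$
For $\nu=0,1,2$ put $U_\nu=\big(e^{i\nu\vartheta}B_0\varphi^{2-\nu}\overline\varphi^{\,\nu}\big)*\kappa$. Up to a negligible error,
$$
U_\nu(t)=e^{i\nu\vartheta(t)}\sum_rc(r)\,r^{-it}\,\hat\kappa\big(\ln r-\nu\ln x(t)\big),
$$
with $c(r)$ as in Lemma~\ref{sel} and $b\ll1/\delta$. In case c) the $c(r)$ depend smoothly on $t/T$.

The non-diagonal terms contribute $o(1)$ to $\Av|U_\nu|^2$. In case b) this holds because the frequencies $\ln r$ are $\gg T^{-1+\delta/2}$ apart. In case c), integration over $t$ leaves $T^{O(\delta)}$ sums
$$
\sum_{am-a'n=l}\frac{\lambda(m)\overline{\lambda(n)}}{\sqrt{mn}}W(m,n),\qquad 1\le a,a',|l|\le T^{O(\delta)},
$$
with coefficients $\ll T^{O(\delta)}$. Here $W$ is supported in a dyadic box with $m,n=T^{1+O(\delta)}$, and each logarithmic derivative of $W$ costs a factor $T^{O(\delta)}$. Such a sum is $\ll T^{-1/4+O(\delta)}$ by the theorem of Blomer and Harcos \cite[Theorem 2 and Remark 12]{BH}, which allows any cuspidal $\pi$. This suffices for small $\delta$.

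To the diagonal terms we apply Lemma~\ref{sel}. For $\nu=1$ we take $\mathcal I$ to be the interval of radius $h^{-1/2}\ln T$ about $\ln x(t)$. For $\nu=2$ every argument of $\hat\kappa$ has modulus at least $\frac12\ln T$. This gives
$$
\Av|U_0|^2\ll\delta^{-O(1)},\qquad \Av|U_1|^2+\Av|U_2|^2\ll\delta^{-O(1)}\big(h^{-1/2}+e^{-1/(2\delta^2)}\big)+o(1).
$$
Also $\Av U_0=1+o(1)$, because for $\nu=0$ all the $r$ are integers and $c(1)=1$.

Let $\mathcal E$ be the set of $t\in[T,2T]$ such that $Z$ changes sign within $h/\ln T$ of $t$. For $t\notin\mathcal E$,
$$
\big|\big(L(\tfrac12+i\,\cdot)\varphi^2\big)*\kappa\big|\le\big(|Z||\varphi|^2\big)*\kappa=\big|\big(Z|\varphi|^2\big)*\kappa\big|.
$$
By \eqref{afe}, such $t$ satisfy $|U_0|\le2|U_1|+|U_2|+4|B_1\varphi^2|*\kappa+o(1)$. With our choice of parameters the right side has average at most $\frac12$. Hence $\Av(|U_0|\mathbf 1_{\mathcal E})\ge\frac13$, and by Cauchy's inequality $\mathcal E$ has measure $\gg_\delta T$. Each sign change accounts for measure at most $2h/\ln T$. So there are $\gg T\ln T$ sign changes. \hfill$\square$

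\begin{center}{\bf \S 5. Proof of main Lemma~\ref{lim}}\end{center}

We need equidistribution of horocycles for functions with no control of derivatives along $\bn$. Fix $\varpi\in C_c^\infty(\R)$ with $\sum_{j\in\Z}\varpi(x+j)=1$.

\begin{lemma}\label{equi}
Let $\Psi$ be smooth of level $M$ and height at most $Y\ge2$. Let $S_k=\sum\|\partial\Psi\|_1$, the sum being over products of at most $k$ right derivatives along $\ba$ and $\bn^-$. For $0<y\le1$ and $r\in\R$, with absolute constants $c,C>0$,
\begin{gather}
\int_0^1|\Psi(\bn(x)\ba(y))|\,dx\ll M^3S_2,\label{trace}\\
\int\varpi(x)e(rx)\Big(\Psi(\bn(x)\ba(y))-\int\Psi\Big)dx\ll y^c\big(MY(1+|r|)\big)^CS_3 .\label{mix}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the group generated by the $\ba(y)$ and $\bn^-(u)$. By Sobolev's inequality on $\mathcal B$, $|\Psi(h)|\ll\sum_\partial\int_{\mathcal U}|\partial\Psi(hb)|\,db$, where $\mathcal U$ is a fixed neighbourhood of $1$ in $\mathcal B$ and $\partial$ has order at most two. In the coordinates $\bn(x)\ba(y)b$, Haar measure is $\asymp y^{-1}dx\,db$. A point of $\Gamma(M)\backslash G$ has $O(1/y)$ representatives of this form with $x$ bounded. Indeed, the bottom row of such a representative is a primitive vector of length $O(y^{-1/2})$ in a given unimodular lattice, and each bottom row occurs $O(1)$ times. This proves \eqref{trace}.

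Convolve $\Psi$ on the right with a bump of width $\varepsilon$ on $\mathcal B$, and then with one on the group of the $\bn(x)$. By \eqref{trace} and the relation $\ba(y)\bn(x)=\bn(xy)\ba(y)$, the integral in \eqref{mix} changes by $O(\varepsilon M^3(1+|r|)S_3)$. The new function and its first derivatives in all directions are $O(\varepsilon^{-4}(MY)^{O(1)}S_3)$.

Now, following Margulis, thicken the horocycle segment $\{\bn(x)\}$ by an $\varepsilon^5$-neighbourhood of $1$ in $\mathcal B$. The map $b\mapsto\ba(y)^{-1}b\,\ba(y)$ does not enlarge this neighbourhood. The integral becomes a matrix coefficient of $\ba(y)$ on the functions of mean zero, with an error $O(\varepsilon(MY)^{O(1)}S_3)$. By Selberg's bound $3/16$ and \cite{CHH}, such coefficients are $O(y^{1/5})$ times the first order Sobolev norms of the two vectors, uniformly in $M$. Taking $\varepsilon$ to be a small power of $y$ gives \eqref{mix}.
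\end{proof}

\emph{Notation.} Let $S(\psi)\le1$, and divide $F$ by $\fm(X)^{1/2}$. Recall that $\fm(X)\ge1/\ln X$. Constants may depend on $M$ and $\alpha$, and $K$ is large. Put
$$
H=e^{K/\ln K},\qquad R=\lfloor\ln^2K\rfloor,\qquad P=K^{C_0},\qquad \cP=\{p:\ P<p\le e^{K/\ln^4K}\},
$$
where the constant $C_0\ge2$ will be chosen at the end. Then $\sum_{p\in\cP}1/p=\ln K-O(\ln\ln K)$. We call a vector of $\cH$ \emph{tame} if it is a sum of at most $H^{O(1)}$ vectors whose level, height and norm $S$ are at most $H^{O(1)}$. In particular $\psi$ is tame.

The action $(\gamma v)(h)=v(\gamma^{-1}h)$ of $\SL_2(\Q)$ on $\cH$ extends, by strong approximation, to an action of $\SL_2(\mathbb A_f)$, where $\mathbb A_f$ is the ring of finite adeles. This action preserves the Hilbert norm $S$, and orthogonality in $\cH$ will refer to $S$. Write
$$v(\bn(x)h)=\sum_{m\in\Q}v_{[m]}(h)e(mx),\qquad \hat v(m,y)=v_{[m]}(\ba(y)).$$
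For a locally constant function $\beta$ on $\mathbb A_f$, let $\beta(m)v$ be obtained by multiplying the $m$-th term by $\beta(m)$. It is a linear combination of rational translates of $v$. If $\beta$ is the indicator of a set $\mathcal U$, we write $\Pi(\mathcal U)v$. Then $\sigma_v(\mathcal U)=S(\Pi(\mathcal U)v)^2$ is a measure on $\mathbb A_f$.

Let $d$ be squarefree, and let $v$ be fixed by $\SL_2(\Z_p)$ for all $p\mid d$. We use two facts.
\begin{itemize}
\item[(i)] For $p\mid d$, the measure $\sigma_v$ is supported on $m\in\Z_p$ and is invariant under $\Z_p^\times$. Indeed, the double coset of $\bn(r)$, $r\in\Q_p$, under $\SL_2(\Z_p)$ depends only on $|r|_p$.
\item[(ii)] $\sigma_v\{m:\ d\mid m\}\ll d^{-1/3}S(v)^2$. Indeed, this measure is the average of the matrix coefficients of $v$ at the elements $\bn(j/d)$, $j\bmod d$, acting at the primes $p\mid d$. Since $v$ has mean zero, the bound $1/4$ towards the Ramanujan conjecture \cite{GJ} shows that the coefficient is $\ll d_1^{-1/2+\varepsilon}S(v)^2$ when $j/d$ has denominator $d_1$.
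\end{itemize}

Now let $v,v'$ be tame. Let $d,d'$ be positive integers and $k,k'$ rational numbers, with all numerators and denominators at most $H^{O(1)}$. If $y_1=e^{-K}H^{O(1)}$, then
\begin{equation}\label{orth}
\begin{aligned}
&\sum_{n\in\Z}\hat v(dn+k,y_1)\overline{\hat v'(d'n+k',y_1)}\ll e^{-cK}\qquad\text{if }k/d\ne k'/d',\\
&\sum_{n\in\Z}|\hat v(dn+k,y_1)|^2\le\sigma_v(k+d\Zh)+O(e^{-cK}).
\end{aligned}
\end{equation}
To see this, put $u(h)=(\Pi(k+d\Zh)v)(\ba(1/d)h\,\ba(d))$, so that
$$u(\bn(x)\ba(y_1))=e(kx/d)\sum_n\hat v(dn+k,y_1)e(nx).$$
Define $u'$ likewise. Apply \eqref{mix}, summand by summand, to $\Psi=u\overline{u'}$ with $r=k'/d'-k/d$. If $r\notin\Z$, then $\int\Psi=0$, because translation by $\bn(1)$ multiplies $\Psi$ by a constant different from $1$. If $r$ is a non-zero integer, then $\int\varpi(x)e(rx)dx=0$. If $u=u'$, then $\int\Psi=\|\Pi(k+d\Zh)v\|_2^2$.

\emph{The spaces $\cN(q)$.} For $p\in\cP$, let $\cN_p$ be the span of the vectors $\gamma\,\nu(m)v$, where $\gamma\in\SL_2(\Z_p)$, the vector $v$ is fixed by $\SL_2(\Z_p)$, and $\nu$ is a function modulo $p$ with mean zero and $\nu(0)=0$. Let $\Pi_p=\Pi\{m\in\Z_p\}$; this is the average over $\bn(\Z_p)$. We claim that
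\begin{equation}\label{tree}
\Pi_p\,\gamma\,\nu(m)v=\begin{cases}\gamma\,\nu(m)v&\text{if }\gamma\infty\equiv\infty\pmod p,\\0&\text{otherwise.}\end{cases}
\end{equation}

A translate $gv$ with $g\in\SL_2(\Q_p)$ depends only on the vertex $go$ of the Bruhat--Tits tree, where $o$ is the base vertex. Let $o_r$, $r\in\mathbb P^1(\mathbb F_p)$, be the neighbours of $o$. We have $\nu(m)v=\sum_{j=1}^{p-1}c_j\bn(j/p)v$ with $\sum c_j=0$. So $\gamma\,\nu(m)v$ is a combination, with coefficients of sum zero, of the translates attached to the $p$ neighbours of $o_{\gamma\infty}$ other than $o$. If $\gamma\infty\equiv\infty$, then $\bn(\Z_p)$ fixes these vertices. Otherwise $\bn(p\Z_p)$ permutes them transitively. This proves \eqref{tree}. The same description shows that $\cN_p$ is orthogonal to all vectors fixed by $\SL_2(\Z_p)$.

For a product $q$ of distinct primes of $\cP$, let $\cN(q)$ consist of the vectors which lie in $\cN_p$ for each $p\mid q$ and are fixed by the closure of $\Gamma(M)$ in $\SL_2(\Z_p)$ for each $p\nmid q$. These spaces are mutually orthogonal and stable under $\SL_2(\Z)$. Their elements have level $Mq^2$.

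We call $f=\sum_qf_q$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item Each $q$ has $O(R)$ prime factors, and $f_q$ is a smooth map from $\R\times\R_+$ to a finite-dimensional subspace of $\cN(q)$.
\item Each $f_q$ is supported where $|x|,t^{\pm1}\le(\ln K)^{O(1)}$, and its derivatives of order at most two are tame.
\item $\Pi(\Zh)\int f_1(x,t)\,dx=0$ for all $t$.
\end{itemize}
Put $\|f\|^2=\iint S(f(x,t))^2dx\,dt/t$.

\begin{lemma}\label{step}
There is $C_1$, depending only on $A$, such that every admissible $f$ satisfies $I(f)\ll K^{C_1}\|f\|+H^{-1}$. Moreover, there is an admissible $f^*$ with
$$
\|f^*\|\ll K^{-1/3}\|f\|,\qquad I(f)=I(f^*)+O\big(K^{C_1}P^{-1/6}\|f\|+H^{-1}\big).
$$
The constants in the definition of admissibility may increase from $f$ to $f^*$.
\end{lemma}

\begin{proof}
\emph{Step 1: the functional equation.} Let $\gamma=\bn^-(c)$ with $N\mid c$ and $0<c\le(\ln K)^{O(1)}$. For $f$ supported in $x\gg1$, define $f^\gamma$ by
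$$f^\gamma\big(\gamma x,\,t/(cx+1)^2\big)=(cx+1)^2\,\gamma f(x,t).$$
Use Lemma~\ref{trans} for $F$ and \eqref{coord} for $f$. The factor $\bn^-(\cdot)$ in \eqref{coord} is removed by applying \eqref{trace} to the square of a derivative. We obtain
\begin{equation}\label{move}
I(f^\gamma)=I(f)+O(e^{-K/4}).
\end{equation}
Likewise $I$ is unchanged if $f(x,t)$ is replaced by $\bn(j)f(x-j,t)$ with $j\in\Z$.

Let $q>1$ have $\omega$ prime factors. After a translation, $f_q$ is supported in $x\ge1$. Put $\gamma_j=\bn^-(jM)$ for $1\le j\le\omega+1$. For $p\mid q$ the points $\gamma_j^{-1}\infty$ are distinct modulo $p$. By \eqref{tree}, the projections $\gamma_j^{-1}\Pi_p\gamma_j$ therefore preserve $\cN_p$ and are mutually orthogonal on it. Hence on $\cN(q)$ the projections $\Theta_j=\prod_{p\mid q}(1-\gamma_j^{-1}\Pi_p\gamma_j)$ commute, and $\prod_j(1-\Theta_j)=0$ by the pigeonhole principle.

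Split $f_q$ orthogonally into pieces fixed by $\Theta_1,\dots,\Theta_{\omega+1}$, and apply \eqref{move} with $\gamma_j$ to the $j$-th piece. We leave $f_1$ alone. At the cost of a factor $(\ln K)^{O(1)}$ in $\|f\|$, we may thus assume that
\begin{equation}\label{good}
\Pi_pf_q=0\quad\text{for all }p\mid q .
\end{equation}

\emph{Step 2: Fourier expansion.} For $k\in\Q$ put $v_k=v_k(t)=\Pi(k+\Zh)\int f(x,t)e(kx)\,dx$. Then
\begin{equation}\label{four}
I(f)=\int\sum_{n\ge1}\overline{F_n(ty/X)}\,\mathcal G_v(n)\,\frac{dt}t,\qquad \mathcal G_v(n)=\sum_k\hat v_k(n+k,ty).
\end{equation}
By \eqref{good} and (i), $v_k\in\cN(q_k)$, where $q_k$ is the product of the primes of $\cP$ in the denominator of $k$. By admissibility, $v_0=0$.

Integrating by parts twice and using \eqref{trace}, we discard all $|k|>H^{O(1)}$ with an error $O(H^{-1})$. Put $\|v\|^2=\sum_kS(v_k)^2$. Parseval's identity, applied in each class of $k$ modulo $1$, gives $\int\|v\|^2dt/t\ll(\ln K)^{O(1)}\|f\|^2$. By \eqref{orth}, the $\ell^2$-norm of $\mathcal G_v$ is at most $\|v\|+O(e^{-cK})$. With \eqref{mass} this proves the first assertion. From now on we omit the errors $O(e^{-cK})$.

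\emph{Step 3: the sieve.} Let $\cP_k$ be the set of $p\in\cP$ for which $k$ is a $p$-adic unit. Since $k\ne0$, it omits at most $K$ primes of $\cP$. For $p\in\cP_k$ put
$$
\nu_p(m)=\mathbf 1_{m\equiv k\,(p)}-\frac{\mathbf 1_{p\nmid m}}{p-1},\qquad
\xi_p(m)=\frac1{p-1}+\nu_p(m)=\mathbf 1_{m\equiv k\,(p)}+\frac{\mathbf 1_{p\mid m}}{p-1}.
$$
Let $\mathcal A_k$ be the set of products of at most $R$ distinct primes of $\cP_k$. We use a variant of Brun's weight,
$$
\beta_k(m)=\sum_{d\in\mathcal A_k}\mu(d)\prod_{p\mid d}\xi_p(m),\qquad v_k^*=\beta_k(m)v_k .
$$
The function $\nu_p$ has mean zero and vanishes at $0$. Hence $v_k^*\in\bigoplus_{d\in\mathcal A_k}\cN(q_kd)$.

Condition the measure $\sigma_{v_k}$ on the set of $p\in\cP_k$ which divide $m$. By (i), the $\nu_p$ become independent with mean zero, and $\nu_p=0$ if $p\mid m$. Expanding $\beta_k$ in products of the $\nu_p$, we see that its mean square is largest when no $p\in\cP_k$ divides $m$. In that case $\beta_k=\sum_{j\le R}(-1)^j\binom\omega j$, where $\omega=\omega(m)$ is the number of $p\in\cP_k$ with $m\equiv k\pmod p$. These congruences are independent events with probabilities $1/(p-1)$. Since $\beta_k^2\le\mathbf 1_{\omega=0}+2^{-R}8^\omega$, we get
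$$S(v_k^*)^2\ll K^{-1}(\ln K)^{O(1)}S(v_k)^2 .$$
Define $f^*(x,t)=\varpi(x)\sum_kv_k^*(t)e(-kx)$. It is admissible, and $\|f^*\|\ll K^{-1/3}\|f\|$. Moreover $I(f^*)$ is given by \eqref{four} with $v^*$ in place of $v$.

\emph{Step 4: multiplicativity.} It remains to estimate $\sum_n\overline{F_n}\,(\mathcal G_{v^*}(n)-\mathcal G_v(n))$. With $\phi$ denoting Euler's function,
$$
\beta_k(m)=\sum_{dd'\in\mathcal A_k}\frac{\mu(dd')}{\phi(d')}\,\mathbf 1_{m\equiv k\,(d)}\mathbf 1_{d'\mid m}.
$$
For fixed $d'$, the sum over $d$ is at most $2^{\omega(m)}\mathbf 1_{d'\mid m}/\phi(d')$ in modulus. By (i), (ii) and \eqref{orth}, the corresponding sequence has $\ell^2$-norm $\ll K^{3/2}\phi(d')^{-1}d'^{-1/6}\|v\|$. The sum of these norms over $d'>1$ is $\ll K^3P^{-1/6}\|v\|$, which is acceptable by \eqref{mass}.

The terms with $d'=1$ and $d>1$ give the sequence
$$
\mathcal G'(n)=\sum_{1<d\mid n}\mu(d)\,\mathcal G_d(n),\qquad \mathcal G_d(n)=\sum_{k:\ d\in\mathcal A_k}\hat v_k(n+k,ty),
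$$
whose norm is $\ll K^{3/2}\|v\|$. Let $\lambda^\circ$ be the multiplicative function with $\lambda^\circ(p^r)=\lambda(p)^r$ for $p\in\cP$, and equal to $\lambda$ on all other prime powers. It differs from $\lambda$ only on multiples of some $p^2$ with $p\in\cP$. Separate the part of $n$ composed of primes of $\cP$, and apply \eqref{mass} to the cofactor. We see that replacing $\lambda$ by $\lambda^\circ$ changes $(F_n)$ by $O(K^{C}P^{-1/2})$ in norm, and that \eqref{mass} holds for $\lambda^\circ$ with an extra factor $K^C$. Here $C$ depends only on $A$.

What is left is a bilinear sum, to which we apply Cauchy's inequality as in \cite{BSZ}. Put $\eta=ty/X$ and use $w_1(du)=2\pi\int_d^\infty(d/s)\,w_2(su)\,ds/s$. The sum becomes
$$
\frac{2\pi}{\fm(X)^{1/2}}\int_1^\infty\sum_n\frac{\overline{\lambda^\circ(n)}}{\sqrt n}w_2(sn\eta)\,\mathcal G''_s(n)\frac{ds}s,\qquad
\mathcal G''_s(n)=\sum_{1<d\le s}\frac ds\,\frac{\mu(d)\overline{\lambda(d)}}{\sqrt d}\,\mathcal G_d(dn).
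$$
For $d\in\mathcal A_k$ we have $d\le H$, and $\sigma_{v_k}(k+d\Zh)\ll S(v_k)^2/d$ by (i). Group the pairs $(k,d)$ according to the value $r=k/d$. Then \eqref{orth} gives
$$
\sum_n|\mathcal G''_s(n)|^2\ll\min(1,H/s)^2\sum_r\Big(\sum_{k/d=r,\ 1<d\in\mathcal A_k}\frac{|\lambda(d)|}d\,S(v_k)\Big)^2 .
$$
In the inner sum $d$ divides the denominator of $r$, which has at most $K$ prime factors. So the sum of $|\lambda(d)|^2/d$ over these $d>1$ is $O(K/P)$. The sum of $1/d$ over $\mathcal A_k$ is $O(K)$. By Cauchy's inequality, the sum over $r$ is therefore $\ll K^2P^{-1}\|v\|^2$. Cauchy's inequality in $n$, the bound \eqref{mass}, and integration over $s$ and $t$ finish the proof.
\end{proof}

Choose $C_0=6(C_1+2)$ and apply Lemma~\ref{step} a total of $\lceil3(C_1+2)\rceil$ times. We find that $I(f)\ll K^{-2}$ for every admissible $f$ with $\|f\|\ll1$.

For $g\in C_c^\infty(\R_+)$ put
$$
\mathcal C(g,y)=\int\sum_{n\ge1}\overline{F_n(ty/X)}\,\hat\psi(n,ty)\,g(t)\frac{dt}t .
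$$
Given $\alpha$, let $g_\alpha(t)=\int\alpha(x,t)\,dx$. The map $\alpha(x,t)\psi-\varpi(x)g_\alpha(t)\Pi(\Zh)\psi$ is admissible. Hence
\begin{equation}\label{diag}
I(\alpha\psi)=\mathcal C(g_\alpha,y)+O(K^{-2}).
\end{equation}
Take $\alpha=\alpha_1(x)g(t)$ with $\alpha_1$ supported in $x>0$, and take $\gamma=\bn^-(M)$, which fixes $\psi$. Apply \eqref{diag} to both sides of \eqref{move}, and change variables from $x$ to $(Mx+1)^{-2}$. For every $u\in C_c^\infty(0,1)$ we obtain
$$
\int\mathcal C(g,ty)\,u(t)\frac{dt}t=\mathcal C(g,y)\int u(t)\frac{dt}t+O(K^{-2}).
$$
The left side is $\mathcal C(g*u,y)$, where $*$ is multiplicative convolution.

Fix $u_0\in C_c^\infty(0,1)$ with $\int u_0\,dt/t=1$. The choice $u=tu_0'$ shows that the derivative of $\mathcal C(g*u_0,e^{-K})$ in $K$ is $O(K^{-2})$. The choice $u=u_0$ then shows that $\mathcal C(g,y)=\ell_g+O(K^{-1})$ for some constant $\ell_g$. Since $g*u_0=u_0*g$, we have $\ell_g=\ell_{u_0}\int g\,dt/t$.

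Together with \eqref{diag} this is the formula of Lemma~\ref{lim}, with $\ell_X(\psi)=\fm(X)^{1/2}\ell_{u_0}$. The invariance of $\ell_X$ follows by letting $K\to\infty$ in \eqref{move} with $\gamma=\bn^-(N)$, and in its analogue for $\bn(1)$. \hfill$\square$

\begin{center}{\bf \S 6. Proof of Lemma~\ref{approx}}\end{center}

Since $L$ is not sparse, there are $y_j<x_j$ such that the function $E(x)(\ln x)^{-1/10}$ increases from $y_j$ to $x_j$ by a factor tending to infinity. We may assume that its maximum on $[y_j,x_j]$ is attained at $x_j$. By \eqref{div}, $\ln x_j/\ln y_j\to\infty$.

\begin{lemma}\label{win}
There are $\eta>0$ and intervals $J_j=[X_j',X_j]$, with $X_j'\ge X_j^\eta$ and $X_j/X_j'\to\infty$, such that
$$
\sum_{n\in J_j}\frac{|\lambda(n)|^2}n\asymp\fm(X_j)\ln\frac{X_j}{X_j'},\qquad
\sum_{n\in J_j}\frac{\lambda(an+b)\overline{\lambda(a'n+b')}}n=o\Big(\fm(X_j)\ln\frac{X_j}{X_j'}\Big)
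$$
for all fixed integers $a,a'\ge1$ and $b,b'$ with $ab'\ne a'b$.
\end{lemma}

\begin{proof}
Suppose first that $\sum_p(1-|\lambda(p)|)^2/p$ diverges. Take $J_j=[x_j^\eta,x_j]$. We have $\sum_{n\le x}|\lambda(n)|^2/n\asymp E(x)$ and $E(x_j^\eta)\le\eta^{1/10}E(x_j)$. So the first relation holds if $\eta$ is small. For the second we argue as in \cite{Hol}. The bound of Nair and Tenenbaum (see \cite{Hen}) gives
$$
\sum_{n\le x}|\lambda(an+b)\lambda(a'n+b')|\ll\frac x{\ln^2x}\exp\sum_{p\le x}\frac{2|\lambda(p)|}p
\asymp x\,\fm(x)\exp\Big(-\sum_{p\le x}\frac{(1-|\lambda(p)|)^2}p\Big),
$$
and this is $o(x\,\fm(x))$.

Now suppose that the series converges. Write $\lambda=|\lambda|u$, where $u$ is multiplicative and $|u|=1$. Let $\rho_z$ be the multiplicative function equal to $|\lambda|$ on powers of primes $p\le z$, and to $1$ on the other prime powers. Each $\rho\in\{|\lambda|^2,|\lambda|\rho_z,\rho_z^2\}$ satisfies $\sum_{p\le x}\rho(p)\ln p/p\sim\ln x$. By Wirsing's theorem \cite{Wir}, its mean over $n\le x$ is asymptotic to $\prod_{p\le x}(1-1/p)\sum_{r\ge0}\rho(p^r)p^{-r}$.

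It follows that $|\lambda|^2$ has mean asymptotic to a constant multiple of $\fm(x)$. It also follows that in $\ell^2[1,x]$, for large $x$, the function $|\lambda|$ is a slowly varying multiple of $\rho_z$, with a relative error which tends to $0$ as $z\to\infty$. Further, $\rho_z$ is a mean square limit of periodic functions. So it suffices to find intervals with $X_j'=X_j^{1-o(1)}$ and $X_j/X'_j\to\infty$ on which
$$\sum_{n\in J_j}u(an+b)\overline{u(a'n+b')}/n=o(\ln(X_j/X_j'))$$
for all pairs of forms as above. By Tao's theorem \cite[Theorem 1.3]{Tao}, such intervals exist if for every $B$ there are arbitrarily large $x$ with
\begin{equation}\label{pret}
\sum_{p\le x}\frac{1-\Real u(p)\overline{\chi(p)}p^{-it}}p\ge B
\end{equation}
for all characters $\chi$ of modulus at most $B$ and all $|t|\le Bx$.

Assume the contrary: for some $B$ and every large $x$, inequality \eqref{pret} fails at a pair $(\chi_x,t_x)$. We compare $x$ with $x'\in[x,x^2]$, as in \cite{Klu}. The triangle inequality and the bound $L(\sigma+it,\chi)\ll(\ln|t|)^{2/3}$, valid for $\sigma\ge1$ and $|t|\ge2$, show that $\chi_x$ and $\chi_{x'}$ are induced by the same character $\chi$, and that $t_x-t_{x'}\ll1/\ln x$. Hence $t_x=t+O(1/\ln x)$ for a fixed $t$, and
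\begin{equation}\label{close}
\sum_p|\lambda(p)-\chi(p)p^{it}|^2/p<\infty .
\end{equation}

Put $s=\sigma+it$ and $\mathcal Z(\sigma)=\exp\sum_p\lambda(p)\overline{\chi(p)}p^{-s}$. For $x\in\Q$ define
$$r(x)=\lim_{\sigma\to1+}\mathcal Z(\sigma)^{-1}\sum_n\lambda(n)e(nx)n^{-s}.$$
By \eqref{close}, $|\mathcal Z(\sigma)|=(\sigma-1)^{-1+o(1)}$, while the twist of $L(s)$ by any character not induced by $\overline\chi$ has size $(\sigma-1)^{o(1)}$. Expanding $e(nx)$ in characters, we see that the limit exists, that $|r(x)|$ depends only on the denominator of $x$, and that $r(a/q)\ne0$ for some reduced fraction $a/q>0$. By Parseval's identity and Cauchy's inequality in each residue class, uniformly in $q'$,
$$
\sum_{j\bmod q'}|r(j/q')|^2\le\limsup_{\sigma\to1+}\frac{\sum|\lambda(n)|^2n^{-\sigma}}{(\sigma-1)|\mathcal Z(\sigma)|^2}\ll1 ,
$$
again by \eqref{close}. On the other hand, integrating Lemma~\ref{trans} against $y^{s-3/2}dy$ gives $|r(a/(q+ca))|=|r(a/q)|\,q/(q+ca)$ for $c=N,2N,\dots$. The series $\sum_c\phi(q+ca)(q+ca)^{-2}$ diverges, so we have a contradiction.
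\end{proof}

Take these intervals $J_j$. Then $\fm(X)\asymp\fm(X_j)$ on $J_j$, and \eqref{ht} gives the stated size of $\mathfrak M_j$. Let $\mathcal V$ be the span of the functions $F(rx+r',ry)$ with $r\in\Q_+$ and $r'\in\Q$. After passing to a subsequence, there is a semi-definite inner product on $\mathcal V$ such that
\begin{equation}\label{leb}
\frac1{\mathfrak M_j}\int_{J_j}\iint\alpha(x,y)\,(F_1\overline{F_2})(x,y/X)\,dx\,dy\,\frac{dX}X\longrightarrow(F_1,F_2)\iint\alpha\,dx\,dy
\end{equation}
for all $F_1,F_2\in\mathcal V$ and $\alpha\in C_c(\R\times\R_+)$. Indeed, $F_1\overline{F_2}$ is periodic in $x$. After integration over $X$, each of its non-constant Fourier coefficients is a finite combination of the correlations in Lemma~\ref{win}, up to an error $O(\fm(X_j))=o(\mathfrak M_j)$ from the ends of $J_j$. The constant coefficient does not depend on $y$, up to the same error. In particular the operators $(\cD_pF_1)(x,y)=F_1(px,py)$ are unitary.

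Write $F_1\sim F_2$ if the average in \eqref{leb} of $|F_1(-1/x,y/x^2)-F_2(x,y)|^2$ tends to zero for every $\alpha$ supported in $x>0$. By \eqref{leb} this relation is linear, preserves norms, and is closed under limits in $\mathcal V$. It implies $\cD_pF_1\sim\cD_p^{-1}F_2$.

For $c\ge1$ and $a\bmod c$, let $F_{a,c}(x,y)=F((x+a)/c,y/c)$; this is a unit vector. Let $\gamma=\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)\in\SL_2(\Z)$ with $c>0$, and put $x'=cx+d$, $y'=cy$. Then
$$
F\big(\gamma x,y/(cx+d)^2\big)=F_{a,c}(-1/x',y'/x'^2),\qquad F(x,y)=F_{-d,c}(x',y').
$$
So it suffices to prove that $F_{a,c}\sim F_{-d,c}$ for $\gamma\in\Gamma(M)$ with $c>0$. The case $c<0$ then follows by passing to $\gamma^{-1}$, and the case $c=0$ is \eqref{leb}. Lemma~\ref{trans} gives
\begin{equation}\label{start}
F_{1,c}\sim F_{-1,c}\qquad(N\mid c),
\end{equation}
since by \eqref{leb} a small neighbourhood of the excluded point $x'=1$ contributes little.

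We now change the numerators in \eqref{start}, by an argument of Tur\'an--Kubilius type. Call a pair $(u,\lambda_0)\in\Zh^\times\times\mathbb C$ \emph{heavy} if $|\lambda_0|^2\ge1/20$ and, for all $c$ and $\varepsilon$, the sum of $1/p$ over the primes $p\equiv u\pmod c$ with $|\lambda(p)-\lambda_0|<\varepsilon$ diverges. For distinct primes $p\equiv p'\equiv u\pmod c$, multiplicativity gives
\begin{align*}
(\cD_pF_{a,c},F_{a/u,c})&=p^{-1/2}\big(\overline{\lambda(p)}+O(1/p)\big),\\
(\cD_pF_{a,c},\cD_{p'}F_{a,c})&=(pp')^{-1/2}\big(\overline{\lambda(p)}\lambda(p')+O(1/p+1/p')\big).
\end{align*}
Given a heavy pair, consider the operator
$$\mathcal T=\Big(\sum p^{-1}\Big)^{-1}\sum p^{-1/2}\cD_p,$$
with sums over a finite set of primes $p\equiv u\pmod c$. We let the set vary so that $\min p\to\infty$, $\sum1/p\to\infty$ and $\max|\lambda(p)-\lambda_0|\to0$. Expanding the squared norms, and using that $\mathcal T$ is normal, we get
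$$\mathcal TF_{a,c}\to\overline{\lambda_0}\,F_{a/u,c},\qquad \mathcal T^*F_{a',c}\to\lambda_0F_{a'u,c}.$$

Let $\mathcal K$ be the set of pairs $(u,\zeta)$, with $u\in\Zh^\times$ and $|\zeta|=1$, such that $F_{a,c}\sim\zeta'F_{a',c}$ always implies $F_{a/u,c}\sim\zeta\zeta'F_{a'u,c}$. It is a closed subsemigroup of a compact group, and hence a group. We have just shown that it contains $(u,\lambda_0/\overline{\lambda_0})$ for every heavy pair.

By the choice of $y_j$ and $x_j$, the primes with $|\lambda(p)|^2\ge1/20$ contribute $\gg\ln(\ln x_j/\ln y_j)$ to $\sum_{y_j<p\le x_j}1/p$. By Mertens' theorem in progressions, their reciprocals have a divergent sum in a proportion $\gg1$ of the reduced classes modulo $c$, uniformly in $c$. By compactness, each such class contains the first coordinate of a heavy pair. So the projection of $\mathcal K$ to $\Zh^\times$ has finite index. It therefore contains all $u\equiv1\pmod M$, for some multiple $M$ of $N$.

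If $(u,\zeta)\in\mathcal K$ and $u\equiv1\pmod N$, then \eqref{start} with $c=N$ forces $\zeta=1$. For $\gamma\in\Gamma(M)$ with $c>0$, choose $u\equiv d\pmod c$. Then $(u,1)\in\mathcal K$, and \eqref{start} gives $F_{a,c}\sim F_{-d,c}$. \hfill$\square$

\begin{center}{\bf \S 7. Proof of Lemma~\ref{sel}: the diagonal sums}\end{center}

Put $z=z_j$ and $\sigma=1/\ln z$. We can write $v(\ln n)=\int\tilde v(\xi)n^{i\xi}d\xi$, where $\int|\tilde v(\xi)|(2+|\xi|\ln z)^Cd\xi\ll_Cb$ for every $C$. Let $c_\xi(r)$ be defined like $c(r)$, with $n^{i\xi}$ in place of $v(\ln n)$.

Factor $r=r_1n_0$, where the rational number $r_1$ is composed of primes $p\le z$ and the integer $n_0$ of primes $p>z$. Only $n_0\le T^2$ occur in $c(r)$, and $|c_\xi(r)|=|c_\xi(r_1)||\lambda(n_0)|n_0^{-1/2}$. We claim that for $s\in\{0,\sigma\}$
\begin{equation}\label{torus}
\sum_{r_1}|c_\xi(r_1)|^2r_1^{2s}\ll(2+|\xi|\ln z)^{O(1)}.
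\end{equation}

Replace $p^{\mp it}$ by $(X_pp^{s})^{\pm1}$, where the $X_p$ are independent and uniformly distributed on the unit circle. By Parseval's identity, the left side of \eqref{torus} is the mean square of $\Omega$ times the Euler product over $p\le z$. This mean square factors over the blocks $z_{k+1}<p\le z_k$.

In each block $\sum1/p\ll1$. So the argument $W$ of $\exp_k$ has $L^n$-norm $O(\sqrt n)$ for every $n$. Hence any fixed moment of $e^W$, and of the Euler factors of the block, is bounded. Also, any fixed norm of $\exp_kW-e^W$ is $O(2^{-k})$. Replacing $\exp_k$ by $\exp$ therefore changes the mean of the block by $O(2^{-k})$.

After this replacement the mean factors over primes. For each choice of $\Omega$, the terms linear in $X_p^{\pm1}$ cancel in the modulus when $s=\xi=0$. The factor at $p$ is therefore
$$1+O\Big(\frac{\min\big(1,(\sigma+|\xi|)\ln p\big)^2}p+p^{-3/2}\Big).$$
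Multiplying over $p\le z$ gives \eqref{torus}. The same computation without the Euler product gives the factor $1+|\lambda(p)|^2/p+O(p^{-3/2})$, which proves the last assertion of the lemma.

The sum of $|\lambda(n_0)|^2/n_0$ over $n_0\le T^2$ is $O(Q_j)$. With \eqref{torus} for $s=0$ and Minkowski's inequality in $\xi$, this proves the first estimate.

For the second estimate we split the sum according to the size of $r_1$. If $r_1>T^{1/4}$, then \eqref{torus} with $s=\sigma$ saves the factor $T^{-\sigma/2}=e^{-1/(2\delta_j^2)}$. If $r_1\le T^{1/4}$, then $n_0\ge T^{1/4}$, and $\ln n_0$ lies in an interval of length $|\mathcal I|$. By \eqref{ht}, the sum of $|\lambda(n_0)|^2/n_0$ over such $n_0$ is $\ll Q_j|\mathcal I|/\ln T$. The lemma is proved. \hfill$\square$

\end{document}
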